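\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Caffarelli-Kohn-Nirenberg inequality]{The Caffarelli-Kohn-Nirenberg inequality below the Felli-Schneider curve: uniqueness, stability and minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Caffarelli-Kohn-Nirenberg inequality
\[
\Big(\int_{\R^N}|x|^{-b(p+1)}|u|^{p+1}dx\Big)^{\frac2{p+1}}\le C_{a,b,N}\int_{\R^N}|x|^{-2a}|\nabla u|^2dx
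\]
in the symmetry breaking region $a<0$, $a<b<b_{FS}(a)$, where the extremal functions are neither radial nor explicit. For every $N\ge3$ we prove that, outside a compact subset of this open region, the extremal function is unique up to the symmetries and nondegenerate, and that a Bianchi-Egnell inequality holds with the power two. This covers all the weights when $p$ is close to $1$ or to $\frac{N+2}{N-2}$. We also prove that just below the Felli-Schneider curve the best stability constant is attained, and that its minimizers are radial although no extremal function is. The main tool is a Pohozaev type identity whose two coefficients vanish exactly on the Felli-Schneider curve and at the Sobolev exponent.

\vspace{3mm}\noindent{\bf Keywords:} Caffarelli-Kohn-Nirenberg inequality; Symmetry breaking; Uniqueness; Bianchi-Egnell type stability.
\end{abstract}

\maketitle

\section{Introduction}
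Let $N\ge3$ and $a<a_c:=\frac{N-2}2$, and let $D^{1,2}_a(\R^N)$ be the completion of $C_c^\infty(\R^N)$ in the norm $(\int|x|^{-2a}|\nabla u|^2dx)^{1/2}$. For $a<b<a+1$, the Caffarelli-Kohn-Nirenberg (CKN) inequality \cite{CKN} reads
\begin{equation}\label{ckn}
\Big(\int_{\R^N}|x|^{-b(p+1)}|u|^{p+1}dx\Big)^{\frac2{p+1}}\le C_{a,b,N}\int_{\R^N}|x|^{-2a}|\nabla u|^2dx .
\end{equation}
Here $C_{a,b,N}$ is the best constant and $p=\frac{N+2(1+a-b)}{N-2(1+a-b)}$ lies between $1$ and $p_c:=\frac{N+2}{N-2}$. Extremal functions exist by \cite{CW}. Put
\[
b_{FS}(a)=\frac{N(a_c-a)}{2\sqrt{(a_c-a)^2+N-1}}+a-a_c,\qquad \Omega=\{(a,b):a<0,\ a<b<b_{FS}(a)\}.
\]
In $\Omega$ no extremal function is radial \cite{FS}. Outside $\Omega$, every positive finite energy solution of the Euler-Lagrange equation is a dilation of the explicit radial solution $W$, by the theorem of Dolbeault, Esteban and Loss \cite{DEL}. See \cite{FLZ} for the recent extension of this dichotomy to other powers of the gradient.

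Much less is known in $\Omega$. Catrina and Wang \cite{CW} studied the limit $a\to-\infty$, and Lin and Wang \cite{LW} proved that extremal functions are axially symmetric. Dolbeault and Esteban \cite{DE} studied the nonradial branch by expansions and numerically. Uniqueness in $\Omega$ is recorded as an open problem by Wei and Wu in \cite{WW2}.

This problem also stands in the way of the stability theory that began with Bianchi and Egnell \cite{BE}. Let $\mathcal Z$ be the set of extremal functions of \eqref{ckn} and
\begin{equation}\label{cbe}
c_{BE}=\inf_{u\notin\mathcal Z\cup\{0\}}\E(u),\qquad
\E(u)=\frac{\|u\|^2_{D^{1,2}_a}-C_{a,b,N}^{-1}\big\||x|^{-b}u\big\|^2_{L^{p+1}}}{\dist^2_{D^{1,2}_a}(u,\mathcal Z)} .
\end{equation}
Above the Felli-Schneider curve one has $c_{BE}>0$ \cite{WW1}, and the dependence on the dimension is studied in \cite{LiW}. Following K\"onig \cite{K}, Wei and Wu \cite{WW2} found minimizers of \eqref{cbe} away from the curve, and they expect none just above it. On the curve the right power of the distance is four, by Frank and Peteranderl \cite{FP}. All these works rest on the formula for $W$.

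We call an extremal function for $(a,b)\in\Omega$ \emph{nondegenerate} if the kernel of the linearized Euler-Lagrange equation is the $N$-dimensional space generated by dilations and rotations. Our main result is the following.

\begin{theorem}\label{T1}
For every $N\ge3$ there is $\eta_N>0$ with the following property. Let $(a,b)\in\Omega$ satisfy one of the conditions
\begin{enumerate}
\item[$(i)$] $b-a<\eta_N$,
\item[$(ii)$] $b_{FS}(a)-b<\eta_N$,
\item[$(iii)$] $a<-1/\eta_N$.
\end{enumerate}
Then the extremal function of \eqref{ckn} is unique up to scalar multiplications, dilations and rotations, and it is nondegenerate.
\end{theorem}

Thus uniqueness can fail only in a compact subset of $\Omega$. In particular, if $p$ is close to $1$ or to $p_c$, it holds for every weight, from the Felli-Schneider curve to $a=-\infty$.

\begin{theorem}\label{T2}
Under the assumptions of Theorem~\ref{T1}, $c_{BE}>0$.
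\end{theorem}

Just below the curve we also answer the existence question for \eqref{cbe}. The minimizers recover the symmetry that the extremal functions have lost.

\begin{theorem}\label{T3}
Let $N\ge3$, fix $p\in(1,p_c)$, and let $(a,b)\in\Omega$ correspond to $p$. If $b_{FS}(a)-b$ is small enough, then $c_{BE}$ is attained and all its minimizers are radial. Moreover, $c_{BE}=(1+o(1))\E(W)\sim b_{FS}(a)-b$ as $b_{FS}(a)-b\to0$.
\end{theorem}

Theorem~\ref{T1} does not solve the uniqueness problem completely. We expect the exceptional compact set to be empty, but we do not prove this. The number $\eta_N$ is not explicit, and $N=2$ is not treated.

If one parameter is frozen, each of the limits $(i)$--$(iii)$ is accessible to known local methods, based on \cite{Han,G}, \cite{FP} and \cite{Kw} respectively. The difficulty is to be uniform in the other parameter. As $p\to1$ or $(a,b)\to(0,0)$, the whole transition from radial to concentrated extremal functions survives in the limit. At $(0,0)$, moreover, the degeneracy of the Felli-Schneider curve meets the degeneracy caused by conformal invariance. Our identity \eqref{I1} factors out both degeneracies exactly. We have not found it in the literature. Its companion \eqref{I2} is the classical Kazdan-Warner identity \cite{KW}. For $p\to1$ we need in addition a Sturm type argument on the sphere, which is given in the appendix.

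\smallskip
\noindent{\bf Notations.} We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the limit under consideration, and $A\sim B$ if $A\lesssim B\lesssim A$. We pass to subsequences freely and omit the index of a sequence.

\section{Preliminaries}
The Emden-Fowler transformation $u(x)=|x|^{a-a_c}v(-\ln|x|,x/|x|)$ identifies $D^{1,2}_a(\R^N)$ with $H^1(\Cy)$, where $\Cy=\R\times\Sp^{N-1}$ has coordinates $(t,\theta)$. It turns \eqref{ckn} into
\[
\D(v):=\|v\|^2-S\|v\|_{p+1}^2\ge0,\qquad \|v\|^2=\int_\Cy|\nabla v|^2+\Lambda v^2,\qquad S=C_{a,b,N}^{-1},
\]
where $\Lambda=(a_c-a)^2$. We put
\[
d=N-1,\quad \lambda=(p-1)\Lambda,\quad \lambda_{FS}=\frac{4d}{p+3},\quad \delta=\lambda-\lambda_{FS},\quad \ve=N+2-(N-2)p .
\]
The map $(a,b)\mapsto(p,\lambda)$ is a homeomorphism of $\Omega$ onto $\{1<p<p_c,\ \lambda>\lambda_{FS}\}$. On this set $\lambda>1$ and $\Lambda>a_c^2\ge\frac14$.

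Let $z=\theta_N$ and $O=(0,e_N)$, and let $r$ be the distance to $O$. By \cite{CW}, minimizing sequences for $S$ are relatively compact up to scalar multiplications and translations. By \cite{CW,LW}, every extremal function for $(a,b)\in\Omega$ is, up to the symmetries, a smooth positive function $u(t,z)$ which is even in $t$, decreasing in $|t|$, nondecreasing and nonconstant in $z$, and solves
\begin{equation}\label{EL}
-\Delta u=\Lambda(u^p-u)=\lambda g_p(u),\qquad g_p(u)=\frac{u^p-u}{p-1}.
\end{equation}
We call such a $u$ \emph{normalized}. We set $g_1(u)=u\ln u$. The operator $L=-\Delta-\lambda g_p'(u)$ has Morse index one. For fixed parameters, $u$ and the elements of $\ker L$ are $O(e^{-\nu|t|})$, with two derivatives, for every $\nu<\sqrt\Lambda$.

For $j<N$ let $R_j=\theta_j\partial_{\theta_N}-\theta_N\partial_{\theta_j}$, and let $R_{12}=R_2R_1$. For a function $f(t,z)$ we have $R_jf=\theta_jf_z$ and $R_{12}f=\theta_1\theta_2f_{zz}$. For any $f$,
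\begin{equation}\label{ibp}
\int_{\Sp^{N-1}}zf=\int_{\Sp^{N-1}}\theta_jR_jf .
\end{equation}
Differentiating \eqref{EL}, we get
\begin{equation}\label{der}
L(R_ju)=0,\qquad L(R_{12}u)=\lambda pu^{p-2}R_1u\,R_2u .
\end{equation}
By the strong maximum principle, $R_ju>0$ on $\{\theta_j>0\}$.

We treat uniqueness and nondegeneracy together. A \emph{bad triple} $(u,v,\vp)$ consists of two normalized extremal functions $u,v$ for the same parameters and a function $\vp(t,z)\ne0$, even in $t$, such that either $\vp$ is a multiple of $u-v$, or $u=v$ and $\vp\in\ker L$. We write $w=u+v$ and $u_\sigma=\sigma u+(1-\sigma)v$. In both cases
\begin{equation}\label{phi}
-\Delta\vp=V\vp,\qquad V=\lambda\int_0^1g_p'(u_\sigma)\,d\sigma .
\end{equation}

\begin{lemma}\label{Lbad}
If there is no bad triple, then the extremal function is unique up to the symmetries and nondegenerate.
\end{lemma}
\begin{proof}
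Uniqueness is clear. The Dirichlet problem for $L$ on $\{\theta_1>0\}$ has the positive solution $R_1u$, which therefore spans its kernel. Likewise $u_t$ spans the Dirichlet kernel on $\{t>0\}$. Decompose $\ker L$ into spherical harmonics of $(\theta_1,\dots,\theta_{N-1})$. Each degree $l\ge1$ contains a harmonic that is odd in $\theta_1$. Hence these degrees contribute only the span of the $R_ju$. In degree zero, the part that is odd in $t$ is spanned by $u_t$, and the even part is trivial by assumption.
\end{proof}

The next estimate is uniform in $p$ and $\lambda$. We also use it with $v=u$, in which case $-\Delta-V=L$.

\begin{lemma}\label{Ltail}
Let $0<s<1$ and $w_s=e^{-4/(1-s)}$. Suppose that $h\to0$ at infinity and that $|(-\Delta-V)h|\le\lambda Kw^s$ on $\{w\le w_s\}$. Then
\[
|h|\le C_s\big(K+\max_{w\ge w_s}|h|\big)w^s\quad\text{on }\Cy .
\]
\end{lemma}
\begin{proof}
By convexity, $-\Delta w\ge2\lambda g_p(w/2)$ and $V\le\lambda g_p'(w)$. Since $p-s2^{1-p}\le1-s+2(p-1)$, we obtain
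\[
(-\Delta-V)w^s\ge\lambda w^s\Big[(1-s)\frac{1-w^{p-1}}{p-1}-2w^{p-1}\Big].
\]
For $w<1$ the fraction is at least $w^{p-1}\ln\frac1w$, and also at least $\frac{1-w^4}4$. So on $\{w\le w_s\}$ the bracket is at least $\frac{1-s}{10}$. On this set $V\le0$, and the maximum principle gives the claim.
\end{proof}

\begin{lemma}\label{Lcpt}
Let $u$ be a sequence of normalized extremal functions with $p\to p_0\in[1,p_c]$ and $\lambda\to\lambda_0\le\infty$.
\begin{enumerate}
\item[$(1)$] If $p_0<p_c$, then $u(O)=\max u$ is bounded.
\item[$(2)$] If $u(O)$ is bounded, then $u\to0$ as $\sqrt\lambda\,r\to\infty$, uniformly along the sequence. Moreover, $u$ converges in $C^\infty_{loc}$ to a positive, exponentially decaying solution $u_0$ of $-\Delta u_0=\lambda_0g_{p_0}(u_0)$ on $\Cy$. If $\lambda_0=\infty$, this holds after dilating $\Cy$ by $\sqrt\lambda$ about $O$, with the limit equation $-\Delta u_0=g_{p_0}(u_0)$ on $\R^N$.
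\end{enumerate}
\end{lemma}
\begin{proof}
Dilate $\Cy$ by $\sqrt\lambda$. The resulting cylinders have uniformly bounded geometry, and
\[
\|u\|_{p+1}^{p-1}=\min_\chi\frac{(p-1)\|\nabla\chi\|_2^2+\|\chi\|_2^2}{\|\chi\|_{p+1}^2}.
\]
A cut-off function in a unit ball and H\"older's inequality bound this by $1+C(p-1)$. Thus $\|u\|_{p+1}\lesssim1$.

If $p_0<p_c$, choose $p_1>p_0$ with $N(p_1-1)/2<p_0+1$. Then $-\Delta u\le g_{p_1}(u)\lesssim u^{p_1-1}u$, and the local boundedness of subsolutions gives $(1)$.

If $u$ is bounded, so is $\nabla u$. If $u(P)\ge\kappa$, then by monotonicity $u\ge\kappa$ along a path from $O$ to $P$. Hence $u\ge\kappa/2$ in a $c\kappa$-neighborhood of this path, and the bound on $\|u\|_{p+1}$ bounds the distance from $O$ to $P$. This is the uniform decay. Since $u(O)\ge1$, the limit is nonzero, and it is positive by the strong maximum principle (see \cite{V} for $p_0=1$). The rest follows from elliptic estimates and comparison with exponentials.
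\end{proof}

\section{Pohozaev type identities}
For a function $u(t,z)$ we write
\[
\A(u)=\int_\Cy z\cosh t\;u^2,\qquad \M(u)=\int_\Cy z\cosh t\;u^{p+1},
\]
where the integral over the sphere is always taken first. By \eqref{ibp}, both numbers are positive for a normalized extremal function.

\begin{proposition}\label{Pid}
Let $u$ be a normalized extremal function and $\omega_*=\sqrt{d(p-1)/(p+3)}<1$. Then
\begin{align}
\ve\int_\Cy z\cosh(\omega_*t)\,|\nabla_\theta u|^2&=d\,\delta\int_\Cy z\cosh(\omega_*t)\,u^2,\label{I1}\\
\frac{\ve\Lambda}{2(p+1)}\,\M(u)&=(\Lambda-a_c^2)\,\A(u).\label{I2}
\end{align}
\end{proposition}
\begin{proof}
Let $A,T,D,M$ be the integrals over $\Sp^{N-1}$ of $zu^2$, $zu_t^2$, $z|\nabla_\theta u|^2$ and $\Lambda zu^{p+1}$. Let $J=\int_{\Sp^{N-1}}u_t\nabla_\theta z\cdot\nabla_\theta u$. These are functions of $t$. The Hessian of $z$ on the sphere is $-z$ times the metric. Multiplying \eqref{EL} by $zu$, by $\nabla_\theta z\cdot\nabla_\theta u$ and by $zu_t$, and integrating over the sphere, we find
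\begin{align*}
\tfrac12(A''-dA)&=T+D+\Lambda A-M,\\
J'&=\tfrac d2T+\tfrac{d-2}2D+\tfrac d2\Lambda A-\tfrac d{p+1}M,\\
J&=\big(\tfrac12(T-D-\Lambda A)+\tfrac1{p+1}M\big)'.
\end{align*}
Eliminate $J$ and integrate against $\cosh(\omega t)$ with $0\le\omega\le1$. There are no boundary terms because $2\sqrt\Lambda>1$. Denote these integrals by $\langle\cdot\rangle$. Eliminating $\langle T\rangle$ gives
\[
\Big[\frac{2(d+\omega^2)}{p+1}-(d-\omega^2)\Big]\langle M\rangle+2(1-\omega^2)\langle D\rangle=\Big[2\omega^2\Lambda-\frac{(d-\omega^2)^2}2\Big]\langle A\rangle .
\]
For $\omega=1$ this is \eqref{I2}. For $\omega=\omega_*$ the first bracket vanishes, $1-\omega_*^2=\frac{\ve}{p+3}$, and the last bracket equals $\frac{2d\delta}{p+3}$. This is \eqref{I1}.
\end{proof}

Since $|\nabla_\theta u|^2=\sum_{j<N}(R_ju)^2$, formula \eqref{ibp} turns \eqref{I1} into
\begin{equation}\label{I1r}
\ve\int_\Cy\cosh(\omega_*t)\,\theta_2\,R_1u\,R_{12}u=\delta\int_\Cy\cosh(\omega_*t)\,\theta_1\,u\,R_1u .
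\end{equation}

\begin{proposition}\label{Pdiff}
A bad triple satisfies $\A(u)/\M(u)=\A(v)/\M(v)$ and
\begin{gather}
\ve\int_\Cy\cosh(\omega_*t)\,\theta_2\big(R_1w\,R_{12}\vp+R_1\vp\,R_{12}w\big)=\delta\int_\Cy\cosh(\omega_*t)\,\theta_1R_1(w\vp),\label{D1}\\
\frac{p+1}{\M(u)}\int_\Cy z\cosh t\;\vp\int_0^1u_\sigma^p\,d\sigma=\frac1{\A(u)}\int_\Cy z\cosh t\;w\vp .\label{D2}
\end{gather}
\end{proposition}
\begin{proof}
The first claim follows from \eqref{I2}. If $u\ne v$, subtract the identities \eqref{I1r} and \eqref{I2} for $u$ and $v$. If $u=v$, repeat the preceding computation for $u+s\vp$, with the odd extension of $g_p$. This function solves \eqref{EL} up to an error $o(s)e^{-\nu|t|}$ with $\nu>\frac12$. So both identities hold up to $o(s)$, and we differentiate them at $s=0$.
\end{proof}

\begin{remark}
Identity \eqref{I1r} also gives a short proof of the symmetry of extremal functions on the Felli-Schneider curve, which is due to \cite{DEL}. For a nonradial extremal function, the first Dirichlet eigenvalue of $L$ on $\{\theta_1>0\}$ is zero. So it is positive on $\{\theta_1>0,\ \theta_2>0\}$, and \eqref{der} gives $R_{12}u>0$ there. The left side of \eqref{I1r} is then positive, which is impossible for $\delta=0$.
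\end{remark}

\section{Asymptotic analysis of extremal functions}
In this section $(u,v,\vp)$ is a sequence of bad triples with $p\to p_0$ and $\lambda\to\lambda_0$. We show that it cannot exist in each of the limits relevant to Theorem~\ref{T1}. Unless stated otherwise, $\|\vp\|_\infty=1$.

If $u$ and $v$ are bounded, Lemma~\ref{Ltail} gives $|\vp|\lesssim w^s$ for all $s<1$. If moreover $u$ and $v$ have the same limit $u_0$, then by Lemma~\ref{Lcpt}
\begin{equation}\label{lim}
\vp\to\vp_0\ne0,\quad\text{where $\vp_0\in H^1$ solves the linearized equation at $u_0$.}
\end{equation}
The following lemma allows us to pass to the limit in the identities of Section~3.

\begin{lemma}\label{Ldom}
Let $\lambda_0<\infty$, let $u,v$ be bounded, and put $\eta=\max\{\|R_1u\|_\infty,\|R_1v\|_\infty\}$. Then for every $s\in(0,1)$
\[
|R_ju_\sigma|\lesssim\eta u_\sigma^s,\qquad |R_jV|\lesssim\eta w^{s-1},\qquad |R_j\vp|\lesssim w^s .
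\]
For $s$ close to $1$, the functions $\cosh t\,\big(|R_1w|/\eta+|R_1\vp|\big)w^s$ are bounded by a fixed integrable function.
\end{lemma}
\begin{proof}
The first bound follows from Lemma~\ref{Ltail} for $\sigma=0,1$, and then from concavity. The second follows from $g_p''(u_\sigma)\lesssim1/u_\sigma$ and $u_\sigma\ge\min\{\sigma,1-\sigma\}w$. For the third, apply Lemma~\ref{Ltail} and local elliptic estimates to $(-\Delta-V)R_j\vp=(R_jV)\vp$.

By comparison, $w\lesssim e^{-\nu|t|}$ whenever $\nu^2<\lim\Lambda$. This proves the last claim unless $\lim\Lambda=\frac14$, which forces $N=3$ and $p_0=5$. In that case we use the barrier $\beta=\theta_1e^{-5|t|/4}$ on $\{\theta_1>0,\ |t|>T\}$. For large $T$ we have $V\le0$ there, so $(-\Delta-V)\beta\ge\frac7{16}\beta$. The same holds for the linearized operators at $u$ and $v$. Hence $|R_1w|\lesssim\eta\beta$. Since $g_p''$ is now bounded, $|R_1V|\lesssim\beta$, and so $|R_1\vp|\lesssim\beta$.
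\end{proof}

The bounds on $R_1u$ do not involve $\vp$, so they apply to any bounded sequence of normalized extremal functions, with $v=u$.

\begin{proposition}\label{Prad}
Let $p_0\in[1,p_c]$ and $\lambda_0=\lambda_{FS}(p_0)$. Then $u$ and $v$ cannot both converge to the positive even solution $\Psi(t)$ of the limit equation.
\end{proposition}
\begin{proof}
Suppose that they do. Let $H=-\partial_t^2-\lambda_0g_{p_0}'(\Psi)$. Its first eigenvalue is $-\lambda_0(p_0+3)/4=-d$, with eigenfunction $\psi=(\Psi/\Psi(0))^{(p_0+1)/2}$. Its second eigenvalue is $0$, with eigenfunction $\Psi'$. So the kernel of $H-\Delta_\theta$ is spanned by $\Psi'$ and $\psi\theta_1,\dots,\psi\theta_N$.

{\bf Step 1.} We expand $u$. Let $\eta=\|R_1u\|_\infty$, which tends to $0$. By \eqref{der}, Lemma~\ref{Ldom} and the sign of $R_1u$,
\begin{equation}\label{R1}
R_1u/\eta\to\theta_1\psi .
\end{equation}
The right side of the second equation in \eqref{der} is $O(\eta^2u^s)$ for every $s<1$. We claim that $R_{12}u/\eta^2$ is bounded. Otherwise we divide it by its maximum and use Lemma~\ref{Ltail}. In the limit we get a nonzero element of the kernel that is odd in both $\theta_1$ and $\theta_2$, and there is none. Hence $|R_{12}u|\lesssim\eta^2u^s$ and
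\[
R_{12}u/\eta^2\to\theta_1\theta_2\chi(t),\qquad\text{where}\quad(H+2N)\chi=\lambda_0g_{p_0}''(\Psi)\psi^2 .
\]
Since $H+2N>0$, we have $\chi>0$. Now \eqref{I1r} and Lemma~\ref{Ldom} give
\begin{equation}\label{kappa}
\frac{\delta}{\ve\eta^2}\to\kappa:=\frac{\int_\Cy\cosh(\omega_*t)\,\theta_1^2\theta_2^2\,\psi\chi}{\int_\Cy\cosh(\omega_*t)\,\theta_1^2\,\Psi\psi}\in(0,\infty),
\end{equation}
with $\omega_*$ evaluated at $p_0$. The same holds for $v$. Therefore $\|R_1v\|_\infty/\eta\to1$.

{\bf Step 2.} We expand $\vp$. By \eqref{lim} we may assume that $\vp\to z\psi$, so that $R_j\vp\to\theta_j\psi$. We have
\[
(-\Delta-V)R_{12}\vp=R_1V\,R_2\vp+R_2V\,R_1\vp+(R_{12}V)\vp .
\]
By Step 1 and $|g_p'''(u_\sigma)|\lesssim u_\sigma^{-2}$, we have $|R_{12}V|\lesssim\eta^2w^{2s-2}$ for $\frac12<s<1$. So the right side is $O(\eta w^s)$ for every $s<1$. Divided by $\eta$, it converges to $2\lambda_0g_{p_0}''(\Psi)\psi^2\theta_1\theta_2$. As in Step 1, $|R_{12}\vp|\lesssim\eta w^s$ and $R_{12}\vp/\eta\to2\theta_1\theta_2\chi$. Consequently
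\[
\eta^{-2}\big(R_1w\,R_{12}\vp+R_1\vp\,R_{12}w\big)\to6\,\theta_1^2\theta_2\,\psi\chi,\qquad R_1(w\vp)\to2\,\theta_1\Psi\psi .
\]
By \eqref{D1}, $\delta/(\ve\eta^2)\to3\kappa$. This contradicts \eqref{kappa}.
\end{proof}

\begin{proposition}\label{Psub}
If $p_0<p_c$, then $p_0>1$ and $\lambda_{FS}(p_0)<\lambda_0<\infty$.
\end{proposition}
\begin{proof}
By Lemma~\ref{Lcpt}, $u$ and $v$ have limits $u_0$ and $v_0$.

We first describe the limit when $p_0=1$. If $-\Delta u_0=\lambda_0u_0\ln u_0$, then $f=2\partial_tu_0+\lambda_0tu_0$ belongs to $L^2$ and solves $-\Delta f=\lambda_0f\ln u_0$. Thus $\operatorname{div}(u_0^2\nabla(f/u_0))=0$, and Caccioppoli's inequality shows that $f/u_0$ is constant. Since $f$ is odd in $t$, it vanishes. On $\Cy$ this gives
\begin{equation}\label{split}
u_0=\exp\Big(\frac12-\frac{\lambda_0t^2}4+U(z)\Big),\qquad \Delta_\theta U+|\nabla_\theta U|^2+\lambda_0U=0,\quad U'\ge0 .
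\end{equation}
On $\R^N$ the argument applies to each coordinate and gives $u_0=e^{N/2-|x|^2/4}$.

{\bf Case 1:} $\lambda_0=\infty$. The limits of $u,v,\vp$ are even in each coordinate of $\R^N$. If $p_0>1$, the positive decaying solution is unique up to translations, and the kernel of its linearization is spanned by its partial derivatives \cite{GNN,Kw,CGNT}. If $p_0=1$, the linearized operator is $-\Delta+\frac{|x|^2}4-\frac N2-1$, whose kernel is again spanned by the partial derivatives of $u_0$. So $u_0=v_0$ and there is no even kernel, contrary to \eqref{lim}.

{\bf Case 2:} $\lambda_0=\lambda_{FS}(p_0)$. Then $u_0=v_0=\Psi$, by \cite{DEL} if $p_0>1$ and by \eqref{split} and Lemma~\ref{Lsph} if $p_0=1$. This contradicts Proposition~\ref{Prad}.

{\bf Case 3:} $p_0=1$ and $d<\lambda_0<\infty$. By \eqref{split}, the linearized operator at $u_0$ is
\[
\Big(-\partial_t^2+\frac{\lambda_0^2t^2}4-\frac{\lambda_0}2\Big)+L_\theta,\qquad L_\theta=-\Delta_\theta-\lambda_0(U+1).
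\]
On even functions the first summand has the eigenvalues $0,2\lambda_0,4\lambda_0,\dots$. The first eigenvalue of $L_\theta$ is $-\lambda_0$, with eigenfunction $e^U$. If $U=0$, then $d-\lambda_0$ is a second negative eigenvalue. This is impossible, because $u$ has Morse index one and converges locally to $u_0$. The same applies to $v_0$, so $u_0=v_0$ by Lemma~\ref{Lsph}. By the list of eigenvalues, $\vp_0=e^{-\lambda_0t^2/4}h(z)$ with $L_\theta h=0$. Lemma~\ref{Lsph} gives $h=0$, contrary to \eqref{lim}.
\end{proof}

We turn to $p_0=p_c$. On $\Cy$ dilated by $\sqrt\Lambda$, the minimum of $(\|\nabla\chi\|_2^2+\|\chi\|_2^2)/\|\chi\|_{p+1}^2$ is $\|u\|_{p+1}^{p-1}$. Test functions with small support therefore give
\begin{equation}\label{en}
\limsup\Lambda^{N/2}\int_\Cy u^{p+1}\le S_N^{N/2},
\end{equation}
where $S_N$ is the Sobolev constant. By conformal invariance, the Sobolev inequality on $\Cy$ reads $\int|\nabla f|^2+a_c^2f^2\ge S_N\|f\|_{p_c+1}^2$. By \cite{A,T}, its positive extremal functions that are even in $t$ and nondecreasing functions of $z$ are the multiples of
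\[
U_\varrho=c_N(1-\varrho^2)^{a_c/2}(\cosh t-\varrho z)^{-a_c},\qquad0\le\varrho<1 .
\]
We choose $c_N$ so that $U_\varrho$ solves \eqref{EL} with $p=p_c$ and $\Lambda=a_c^2$.

\begin{lemma}\label{Lbdd}
There is a smooth positive function $\mathsf R$ on $[0,1)$, with $\mathsf R'<0$ on $(0,1)$, such that $\A(U_\varrho)=\mathsf R(\varrho)\M(U_\varrho)$. If $p\to p_c$ and $u(O)$ is bounded, then $\Lambda\to a_c^2$, $u\to U_\varrho$ for some $\varrho$, and $\A(u)/\M(u)\to\mathsf R(\varrho)$.
\end{lemma}
\begin{proof}
Expanding in powers of $\varrho$ and evaluating the beta integrals, we find for $j>0$
\[
\int_\Cy\frac{z\cosh t}{(\cosh t-\varrho z)^{j}}=C_j\,\varrho\;{}_2F_1\Big(\frac j2,\frac j2+1;\frac N2+1;\varrho^2\Big),\qquad C_j>0 .
\]
The choice $j=N$ gives $\M(U_\varrho)=C\varrho$. The choice $j=N-2$ and Euler's transformation give
\[
\mathsf R(\varrho)=C'(1-\varrho^2)\sum_{l\ge0}\frac{(2)_l}{(N/2+1)_l}\varrho^{2l},\qquad C'>0 .
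\]
Since $N>2$, the coefficients of the sum decrease strictly. So $\mathsf R=C'(1-\sum_{l\ge1}b_l\varrho^{2l})$ with all $b_l>0$, which proves the first claim.

Let $u(O)$ be bounded. Let $u_0$ be the limit of $u$ after dilating by $\sqrt\Lambda$, and let $\Lambda_0=\lim\Lambda\le\infty$. The Sobolev inequality, the limit equation and \eqref{en} give
\[
S_N\|u_0\|^2_{p_c+1}+(1-a_c^2/\Lambda_0)\|u_0\|_2^2\le\|u_0\|_{p_c+1}^{p_c+1}\le S_N\|u_0\|_{p_c+1}^2 .
\]
Hence $\Lambda_0=a_c^2$ and $u\to U_\varrho$ for some $\varrho$. If $\varrho>0$, the last claim follows from \eqref{ibp} and Lemma~\ref{Ldom}. If $\varrho=0$, we divide $\A(u)$ and $\M(u)$ by $\|R_1u\|_\infty$ and use \eqref{R1}. Since $\partial_\varrho U_\varrho|_{\varrho=0}$ is a multiple of $z\psi$, the quotient tends to $\mathsf R(0)$.
\end{proof}

If $m:=u(O)\to\infty$, we define $\mu$ by $\Lambda m^{p-1}\mu^2=N(N-2)$. Then $\bar\mu:=\mu\sqrt\Lambda\to0$. We put
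\[
B(x)=(1+|x|^2)^{-a_c},\qquad
\ell(\bar\mu)=\begin{cases}1/\bar\mu,&N=3,\\ \ln(1/\bar\mu),&N=4,\\ 1,&N\ge5.\end{cases}
\]
The next lemma follows the classical blow-up analysis of \cite{Han}. We need it uniformly for $a_c^2<\Lambda<\infty$.

\begin{lemma}\label{Lblow}
Let $p\to p_c$ and $m\to\infty$. Then $u(\mu x)/m\to B$ in normal coordinates at $O$, and
\begin{equation}\label{ratio}
\A(u)/\M(u)=(c+o(1))\,\bar\mu^2\ell(\bar\mu),
\end{equation}
where $c>0$ depends only on $N$ and $\lim\Lambda$.

Suppose in addition that $v(O)/m\to1$, and normalize $\|\vp\|_\infty=m$. Then, up to a sign, $\vp(\mu x)/m\to Z:=\frac{1-|x|^2}{1+|x|^2}B$. The left side of \eqref{D2} tends to $0$, and its right side tends to $-\min\{2,\frac4{N-2}\}$.
\end{lemma}
\begin{proof}
{\bf Step 1.} The convergence to $B$ follows from the classification of the positive solutions of $-\Delta f=N(N-2)f^{p_c}$ in \cite{CGS}. We have
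\[
\Lambda^{N/2}\mu^Nm^{p+1}=(N(N-2))^{N/2}m^{\ve/2},\qquad (N(N-2))^{N/2}\int_{\R^N}B^{p_c+1}=S_N^{N/2}.
\]
So \eqref{en} shows that $\limsup\Lambda^{N/2}\int_{r>K\mu}u^{p+1}$ tends to $0$ as $K\to\infty$. We claim that for every $\kappa>0$ there is $K$ such that eventually
\begin{equation}\label{small}
\Lambda u^{p-1}\le\kappa(\Lambda+r^{-2})\quad\text{for }r\ge K\mu .
\end{equation}
Suppose that this fails at $P$. Let $\rho=\frac12\min\{r(P),\Lambda^{-1/2}\}$, and let $P'$ maximize $(\rho-\dist(\cdot,P))_+^2u^{p-1}$. Then $u(P')^{p-1}\ge\kappa$. By the gradient estimate, $u\ge u(P')/2$ on a ball about $P'$ of radius $c_\kappa(\Lambda u(P')^{p-1})^{-1/2}$, contained in $\{r>K\mu/2\}$. This ball contributes at least $c'_\kappa>0$ to $\Lambda^{N/2}\int u^{p+1}$, which is impossible for large $K$.

{\bf Step 2.} We prove pointwise estimates for $h=u$ and, under the additional assumption, for $h=v$ and $h=\vp$. In each case $-\Delta h+\Lambda h=Qh$, where $Q\ge0$ satisfies the bound \eqref{small}.

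The function $\Gamma=(\cosh t-z)^{-a_c}$ is a multiple of the Green function of $-\Delta+a_c^2$ with pole $O$. It satisfies $a_c^2+|\nabla\ln\Gamma|^2\sim1+r^{-2}$ and
\begin{equation}\label{bar}
(-\Delta+\Lambda)\Gamma^j=\big[\Lambda-ja_c^2+j(1-j)|\nabla\ln\Gamma|^2\big]\Gamma^j .
\end{equation}
For $j=s\in(0,1)$ the bracket is $\gtrsim\Lambda+r^{-2}$. By \eqref{small} and comparison, $|h|\lesssim m(\mu^{N-2}\Gamma)^s$ for $r\ge K\mu$. Taking $s$ close to $1$, we get
\begin{equation}\label{src}
|Qh|\lesssim m\mu^{-2}(1+r/\mu)^{-N-1}.
\end{equation}
The Green function of $-\Delta+\Lambda$ is at most that of $-\Delta+a_c^2$, so it is $\lesssim\dist^{2-N}$. Green's formula and a second comparison with $\Gamma^s$ give
\begin{equation}\label{ptw}
|h|\lesssim m(1+r/\mu)^{2-N}\ \text{ on }\Cy,\qquad |h|\lesssim m\mu^{N-2}\Gamma^s\ \text{ for }r\ge1 .
\end{equation}
If $\Lambda\to\infty$, then \eqref{bar} with $j=3$ also gives, for a large fixed $T$,
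\begin{equation}\label{far}
|h|\lesssim m\bar\mu^{N-2}(\Lambda^{-a_c}\Gamma)^3\quad\text{for }\sqrt\Lambda\,r\ge T .
\end{equation}

Let $h_0$ be the limit of $h(\mu x)/m$, and let $[h_0]=\lim_{|x|\to\infty}|x|^{N-2}h_0$. Let $G$ be the Green function of $-\Delta+\Lambda$ with pole $O$, normalized by $r^{N-2}G\to1$ at $O$. By \eqref{src}, the source $Qh$ concentrates at the scale $\mu$. So Green's formula yields
\begin{equation}\label{green}
h=([h_0]+o(1))\,m\mu^{N-2}G\quad\text{where $r/\mu\to\infty$ and $\sqrt\Lambda\,r$ is bounded.}
\end{equation}

{\bf Step 3.} For two such functions $h,\tilde h$ we claim that
\begin{equation}\label{quad}
\frac1{m^2\mu^N\ell(\bar\mu)}\int_\Cy z\cosh t\;h\tilde h\to
\begin{cases}\int_{\R^N}h_0\tilde h_0,&N\ge5,\\ c'[h_0][\tilde h_0],&N=3,4,\end{cases}
\end{equation}
where $c'>0$ depends only on $N$ and $\lim\Lambda$.

For $N\ge5$ this follows from \eqref{ptw} by dominated convergence.

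For $N=4$, \eqref{ptw} and \eqref{far} show that only the region $\mu\ll r\ll\Lambda^{-1/2}$ contributes to the logarithm. There $z\cosh t\to1$ and $r^2G\to1$, so \eqref{green} gives the claim.

For $N=3$ we use \eqref{green}, with the domination \eqref{ptw} near $O$. If $\Lambda\to\infty$, then \eqref{far} controls the tail and $c'=\int_{\R^3}|x|^{-2}e^{-2|x|}dx$. If $\Lambda$ is bounded, then $h=O(m\mu)$ in $C^2$ near $\{|t|=1\}$. The barrier in the proof of Lemma~\ref{Ldom} gives $|R_1h|\lesssim m\mu e^{-5|t|/4}$ for $|t|\ge1$, which controls the tail by \eqref{ibp}. In this case $c'$ is a positive multiple of $\int_\Cy z\cosh t\,G_0^2$, where $G_0=\lim G$. This is positive, because $G_0$ is nondecreasing in $z$ by \eqref{green} and is not constant in $z$.

{\bf Step 4.} By \eqref{ptw}, $\M(u)=(1+o(1))m^{p+1}\mu^N\int B^{p_c+1}$. Together with \eqref{quad}, this proves \eqref{ratio}.

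By \eqref{ptw}, the limit of $\vp(\mu x)/m$ has supremum norm one and finite energy. It is even in each coordinate and solves the linearized equation at $B$. By the nondegeneracy of $B$ \cite{BE}, it is $\pm Z$. The limits in \eqref{D2} now follow from \eqref{ptw}, \eqref{quad} and
\[
\int_{\R^N}B^{p_c}Z=0,\qquad[Z]=-[B],\qquad\int_{\R^N}BZ=-\frac2{N-2}\int_{\R^N}B^2\quad(N\ge5).\qedhere
\]
\end{proof}

\begin{proposition}\label{Pcrit}
The case $p_0=p_c$ does not occur.
\end{proposition}
\begin{proof}
Recall that $\A(u)/\M(u)=\A(v)/\M(v)$. This quotient has a positive limit for a bounded sequence by Lemma~\ref{Lbdd}, and it tends to $0$ under blow-up by \eqref{ratio}. So either $u$ and $v$ both blow up, or both are bounded.

In the first case, \eqref{ratio} shows that the quotient of their scales $\bar\mu$ tends to $1$. Hence $v(O)/u(O)\to1$, and Lemma~\ref{Lblow} contradicts \eqref{D2}.

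In the second case, $u$ and $v$ converge to the same $U_\varrho$, since $\mathsf R$ is injective. Proposition~\ref{Prad} excludes $\varrho=0$. If $\varrho>0$, then $\vp_0$ is a nonzero multiple of $\partial_\varrho U_\varrho$, by \eqref{lim}, the symmetries of $\vp$ and \cite{BE}. We pass to the limit in \eqref{D2}, using \eqref{ibp} and Lemma~\ref{Ldom}. This gives $\partial_\varrho\ln\M(U_\varrho)=\partial_\varrho\ln\A(U_\varrho)$, that is, $\mathsf R'(\varrho)=0$. This contradicts Lemma~\ref{Lbdd}.
\end{proof}

\section{Proof of main results}
\noindent\textbf{Proof of Theorem~\ref{T1}:}
Suppose that the theorem fails. By Lemma~\ref{Lbad}, there is a sequence of bad triples whose parameters leave every compact subset of $\Omega$. By Propositions~\ref{Psub} and \ref{Pcrit}, any limit of these parameters satisfies $1<p_0<p_c$ and $\lambda_{FS}(p_0)<\lambda_0<\infty$. So it is a point of $\Omega$, a contradiction.\hfill$\Box$

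\medskip
\noindent\textbf{Proof of Theorem~\ref{T2}:}
We use the argument of \cite{BE}. By Theorem~\ref{T1}, $\mathcal Z$ is a single orbit of the symmetry group, with tangent space $\R u\oplus\ker L$ at $u$. On the orthogonal complement of this space, $\frac12\D''(u)$ is the quadratic form of $L$. There it is nonnegative, has no kernel, and is a compact perturbation of $\|\cdot\|^2$. So it is coercive. Since $\D$ is $C^2$ away from $0$, we get $\D(v)\ge c\dist^2(v,\mathcal Z)$ whenever $\dist(v,\mathcal Z)/\|v\|$ is small. For all other $v$, the compactness of minimizing sequences gives $\D(v)\ge c\|v\|^2\ge c\dist^2(v,\mathcal Z)$.\hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem~\ref{T3}:}
Here $p$ is fixed and $\delta\sim b_{FS}(a)-b$ tends to $0$. Let $\mathcal A=-\Delta+\Lambda$. In this proof $\Psi(t)$ is the positive even solution of $\mathcal A\Psi=\Psi^p$, which corresponds to $W$, and $S_0=\|\Psi\|_{p+1}^{p-1}$.

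The spectrum of $\mathcal Ah=\kappa p\Psi^{p-1}h$ is explicit \cite{FS,WW2}. Besides $\Psi$ and $\Psi'$, there is the eigenspace $X$ spanned by the functions $\Psi^{q}\theta_j$, $1\le j\le N$, where $q=\sqrt{1+d/\Lambda}$. Its eigenvalue $\kappa_1=\frac{q(2q+p-1)}{p(p+1)}$ satisfies $1-\kappa_1\sim\delta$. On the orthogonal complement $Y$ of $\Psi,\Psi'$ and $X$, the eigenvalues are at least $1+c$. Hence, for small $\xi\in X$, the map $y\mapsto\D(\Psi+\xi+y)$ is uniformly convex on a fixed small ball of $Y$.

{\bf Step 1.} We reduce $\D$ to $X$. Let $\Pi$ be the projection onto $Y$. The critical point equation in $Y$ is
\[
y=S\|\Psi+\xi+y\|_{p+1}^{1-p}\,\Pi\mathcal A^{-1}(\Psi+\xi+y)^p .
\]
Since $\mathcal A^{-1}\Psi^p=\Psi$, its right side is analytic near $0$ in the norm $\sup|\cdot|/\Psi$. Its linearization at $0$ is uniformly invertible in this norm. This follows from the spectral gap, elliptic estimates and the barrier $e^{-\sqrt\Lambda|t|}-e^{-(p+1)\sqrt\Lambda|t|/2}$ for large $|t|$. We obtain an analytic solution $y(\xi)=O(\|\xi\|^2)$, with uniform bounds. Put $u_\xi=\Psi+\xi+y(\xi)$. By rotation invariance,
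\[
\D(u_\xi)=\Phi(\|\xi\|^2),\qquad\Phi(0)=\Big(1-\frac S{S_0}\Big)\|\Psi\|^2,\qquad\Phi'(0)=1-\frac S{S_0\kappa_1},
\]
where $\Phi$ has uniformly bounded derivatives.

By \cite{DEL} and compactness, a multiple of the normalized extremal function is close to $\Psi$. By convexity in $Y$, it equals $u_{\xi_0}$ for some $\xi_0$. Put $\alpha=\|\xi_0\|$. By \eqref{ibp}, \eqref{R1} and \eqref{kappa}, $\alpha^2\sim\delta$. Now $\Phi(\alpha^2)=0$ gives $\Phi(0)=O(\delta^2)$, and hence $-\Phi'(0)\sim\delta$. Then $\Phi'(\alpha^2)=0$ gives $\gamma:=\frac12\Phi''(0)\sim1$. Therefore, as $\xi\to0$ and $\delta\to0$,
\[
\D(u_\xi)=(1+o(1))\,\gamma\,(\|\xi\|^2-\alpha^2)^2 .
\]
Every element of $\mathcal Z$ close to $\Psi$ has a nonradial part of norm $(1+o(1))\alpha$. So $\dist(\Psi,\mathcal Z)=(1+o(1))\alpha$ and $\E(\Psi)=(1+o(1))\gamma\alpha^2$.

{\bf Step 2.} We prove that $c_{BE}$ is attained. Let $\E(v)\le(1+\delta)\E(\Psi)$. Then $\D(v)\lesssim\delta\|v\|^2$. By compactness and \cite{DEL}, after a scalar multiplication and a translation we have $v=u_\xi+\rho$, with $\rho\in Y$ and $\xi,\rho=o(1)$. For some fixed $c_1>0$,
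\[
\D(v)\ge\D(u_\xi)+c_1\|\rho\|^2,\qquad\dist(v,\mathcal Z)\le(1+o(1))\big|\|\xi\|-\alpha\big|+\|\rho\| .
\]
By the Cauchy-Schwarz inequality,
\[
\frac1{\E(v)}\le\frac{1+o(1)}{\gamma(\|\xi\|+\alpha)^2}+\frac1{c_1}.
\]
It follows that
\begin{equation}\label{loc}
c_{BE}=(1+o(1))\gamma\alpha^2,\qquad\|\xi\|=o(\alpha),\qquad\|\rho\|=O(\alpha^2).
\end{equation}

Now fix a small $\delta$ and put $\mathcal F=\D-c_{BE}\dist^2(\cdot,\mathcal Z)\ge0$. Let $v_n$ be a minimizing sequence of the above form, with weak limit $v$. By convexity in $Y$, $\D(v_n)\ge\D(v)+c_1\|v_n-v\|^2+o_n(1)$. Also $\dist^2(v_n,\mathcal Z)\le\dist^2(v,\mathcal Z)+\|v_n-v\|^2+o_n(1)$. Since $\mathcal F(v_n)\to0$ and $c_{BE}<c_1$, we get $v_n\to v$ and $\mathcal F(v)=0$. By \eqref{loc}, $\D(v)>0$. So $v$ is a minimizer.

{\bf Step 3.} We prove that every minimizer $v$ is radial. By \eqref{loc}, $v=\Psi+\xi+y$ with $y\in Y$ and $\|y\|=O(\alpha^2)$. Let $\bar v$ be the spherical mean of $v$, and write $v'=v-\bar v=\xi+\zeta$ with $\zeta\in Y$.

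We first compare the deficits. We have $\D'(\bar v)v'=0$. For $0\le s\le1$ and $v_s=\bar v+sv'$,
\[
\tfrac12\D''(v_s)(h,h)\ge\mathcal Q_s(h,h):=\|h\|^2-pS\|v_s\|_{p+1}^{1-p}\int_\Cy|v_s|^{p-1}h^2,
\]
and $S\|v_s\|_{p+1}^{1-p}=1+O(\alpha^2)$. With $f=v_s-\Psi$ we have the pointwise bounds
\begin{align*}
\Psi\,\big||v_s|^{p-1}-\Psi^{p-1}\big|&\lesssim\Psi^{p-1}|f|+|f|^p,\\
\Psi^2\,\big||v_s|^{p-1}-\Psi^{p-1}-(p-1)\Psi^{p-2}f\big|&\lesssim\Psi^{p-1}f^2+|f|^{p+1}.
\end{align*}
Moreover, $|\xi|\lesssim\|\xi\|\Psi$, $\|f-s\xi\|=O(\alpha^2)$ and $\int\Psi^{p-2}\xi^3=0$. Hence
\[
|\mathcal Q_s(\xi,\xi)|\lesssim\alpha^2\|\xi\|^2,\qquad|\mathcal Q_s(\xi,\zeta)|\lesssim\alpha\|\xi\|\|\zeta\|,\qquad\mathcal Q_s(\zeta,\zeta)\gtrsim\|\zeta\|^2 .
\]
Taylor's formula gives
\begin{equation}\label{a}
\D(v)-\D(\bar v)\ge c\|\zeta\|^2-C\alpha^2\|\xi\|^2 .
\end{equation}

Next we compare the distances. Take a point of $\mathcal Z$ closest to $\bar v$, and let $h_e$ be its rotation with axis $e\in\Sp^{N-1}$. All the $h_e$ are closest to $\bar v$, so
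\[
\dist^2(v,\mathcal Z)\le\dist^2(\bar v,\mathcal Z)+\|v'\|^2-2\max_e\langle h_e,v'\rangle .
\]
The function $e\mapsto\langle h_e,v'\rangle$ has mean zero, so its maximum is nonnegative. Let $\xi_e$ be the unit vector of $X$ with axis $e$, and write $\xi=\|\xi\|\xi_{e_0}$. The component of $h_e$ in the spherical harmonics of degree one is $\alpha(\xi_e+o(1))$. Averaging with the probability density $1+e\cdot e_0$ gives
\[
\max_e\langle h_e,v'\rangle\ge\frac\alpha N\big(\|\xi\|-o(1)\|v'\|\big).
\]
Combining these bounds with \eqref{a} and $c_{BE}\sim\alpha^2$, we obtain
\[
0=\mathcal F(v)\ge\mathcal F(\bar v)+c\|\zeta\|^2-C\alpha^2\|v'\|^2+c\alpha^3\big(\|\xi\|-\|\zeta\|\big)_+ .
\]
Suppose that $v'\ne0$. If $\|\xi\|\le2\|\zeta\|$, the right side is positive because $\alpha$ is small. If $\|\xi\|>2\|\zeta\|$, it is positive because $\|\xi\|=o(\alpha)$. Hence $v'=0$.\hfill$\Box$

\section{Appendix: The limit equation on the sphere}
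Here we prove the result used for $p_0=1$. The change of unknown below is in the spirit of the power substitutions of \cite{BV}.

\begin{lemma}\label{Lsph}
Let $\lambda>0$. The equation $\Delta_\theta U+|\nabla_\theta U|^2+\lambda U=0$ on $\Sp^d$ has at most one smooth nonconstant solution $U(z)$ with $U'\ge0$, and none if $\lambda\le d$. For such a solution, the kernel of $-\Delta_\theta-\lambda(U+1)$ contains no nonzero function of $z$.
\end{lemma}
\begin{proof}
Let $\widetilde\Delta=(1-z^2)\partial_z^2-(d+2)z\partial_z$. This is the Laplacian of $\Sp^{d+2}$ on functions of $z$. The function $y=U'$ solves
\begin{equation}\label{y}
\widetilde\Delta y+2(1-z^2)yy'-2zy^2+(\lambda-d)y=0 .
\end{equation}
So $y>0$ on $[-1,1]$ by the strong maximum principle. Put $\tau=\frac2{d+2}$, $\alpha=2-3\tau>0$ and $\beta=2\tau(1-\tau)$. Then $k=\ln y+\tau U$ solves
\begin{equation}\label{k}
\widetilde\Delta k+(1-z^2)\big(k'^2+\alpha yk'-\beta y^2\big)+\lambda-d=0 .
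\end{equation}
If $\lambda\le d$, the strong maximum principle makes $k$ constant, which contradicts \eqref{k}. So $\lambda>d$.

We claim that $y'\le0$. With $\rho=(1-z^2)^{(d+2)/2}e^{2U}$, equation \eqref{y} reads
\[
(1-z^2)(\rho y')'=\rho y\,\big(2zy-(\lambda-d)\big).
\]
On a component of $\{y'>0\}$, the function $\rho y'$ is positive and vanishes at both ends. So the last factor is positive at some point of the component. At that point $z>0$, so the factor increases from there on. Then $\rho y'$ cannot return to zero. This proves the claim, and hence $k'\le\tau y$.

Let $U_1,U_2$ be two solutions, and put $f=U_1-U_2$ and $\zeta=k_1-k_2=\ln(y_1/y_2)+\tau f$. By \eqref{k},
\begin{equation}\label{zeta}
\widetilde\Delta\zeta+(1-z^2)(k_1'+k_2'+\alpha y_1)\zeta'=(1-z^2)f'\,\big[\beta(y_1+y_2)-\alpha k_2'\big].
\end{equation}
The bracket is positive, because $\beta-\alpha\tau=\tau^2$. So on a component of $\{f'>0\}$ the function
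\[
(1-z^2)^{(d+2)/2}e^{k_1+k_2+\alpha U_1}\zeta'
\]
is strictly increasing. At the left end it is nonnegative: either $z=-1$, or $f'=0$ and $\ln(y_1/y_2)$ passes from zero to positive values. At the right end it is nonpositive for the same reason. This is a contradiction, so $f'\le0$. Exchanging $U_1$ and $U_2$, we see that $f$ is constant, and the equation gives $f=0$.

Finally, let $e^Uf(z)$ belong to the kernel. Then $f$ solves the linearized equation, and $\zeta=f'/y+\tau f$ solves \eqref{zeta} with $U_1=U_2=U$. The same argument, applied to $\pm f$, gives $f=0$.
\end{proof}

\end{document}
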